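\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sh}{\mathcal S}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ShArc}{ShArc}
\DeclareMathOperator{\Arc}{Arc}
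\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\title[Short arcs in higher dimension]{Short arcs in higher dimension: The finiteness problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension, which singularities carry only finitely many irreducible families of short holomorphic arcs. In the $\Q$-Gorenstein case they are exactly the log terminal ones. For surfaces this is due to Koll\'ar and N\'emethi.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex affine variety with singular locus $Z$. A short arc is a holomorphic map from the closed unit disc to $X$ that sends the origin, and no other point, to $Z$. The space $\ShArc(X)$ of short arcs was introduced by Koll\'ar and N\'emethi \cite{KN}. Nash \cite{Na} showed that the formal arcs through $Z$ form finitely many irreducible families. The deformations behind his theorem create new intersections with $Z$, so they are not available for short arcs, and $\ShArc(X)$ can have infinitely many components.

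For a normal surface singularity, the components are classified in \cite{KN} by conjugacy classes in the fundamental group of the link. Their number is finite exactly for quotient singularities. Isolated quotient singularities of any dimension are treated there too, while the general higher-dimensional case is left open; see the last section of \cite{KN} and the survey \cite[\S 9]{FP}. Johnson and Koll\'ar \cite[\S 4]{JK} then found the irreducible components for the hypersurfaces $xy=f(z_1,\dots,z_r)$. To our knowledge, no criterion for finiteness was known in dimension three or more.

We give such a criterion in all dimensions, for isolated and nonisolated singularities alike. The space $\ShArc(X)$ has finitely many irreducible components if and only if $X$ has a small modification with log terminal singularities. When $K_X$ is $\Q$-Cartier, this says that $X$ is log terminal. In general, the number of components of multiplicity at most $m$ is eventually a quasi-polynomial in $m$, and we read its degree from pluricanonical forms. The full statement is Theorem \ref{main}.

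The proof studies inclusions between closures of families of arcs, called adjacencies. We realize them by convergent wedges, as was done for the Nash problem in \cite{FdB}, building on \cite{Re}, and for contact loci in \cite[\S 2.6]{dlB}. A Jacobian computation on a wedge rules out enough adjacencies to give one implication. It is the counterpart for short arcs of the theorems on terminal valuations in \cite{FD} and on dlt valuations in \cite{BBLBP}. Most of the work goes into the other implication, where adjacencies have to be constructed. As in \cite[\S 3.1]{dlB}, we construct them on a partial contraction of a resolution. For surfaces that contraction is toric. In higher dimension we use instead the free curves on singular Fano varieties found by Jovinelly, Lehmann and Riedl \cite{JLR}, and a dimension count that pushes the handles of these curves, and their unwanted intersections with $Z$, into the centre of the disc.

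It follows that a log terminal singularity has finitely many connected components of short arcs. We do not determine these components. The expected answer is recorded in Conjecture \ref{conj}.

\section{Short arcs}

Varieties are complex and irreducible. Closures are taken in the Euclidean topology, and $\Delta$ is the open unit disc. For singularities of pairs we follow \cite{KM}.

\subsection{Spaces of holomorphic arcs}
Let $V\subseteq\CC^N$ be an affine variety of dimension $n$, and let $Z\subsetneq V$ be a Zariski closed subset containing $\Sing V$, with ideal $I_Z$. An \textbf{arc} is a map $\gamma:\ol\Delta\to V$ that is holomorphic in a neighbourhood of $\ol\Delta$. We write $\Arc^\circ(V,Z)$ for the space of arcs with $\gamma(\partial\Delta)\cap Z=\emptyset$, with the topology of uniform convergence. An arc is \textbf{short} if $\gamma^{-1}(Z)=\{0\}$. A \textbf{holomorphic family} over a reduced complex space $T$ is a continuous map $T\to\Arc^\circ(V,Z)$ for which $\Delta\times T\to V$ is holomorphic.

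For a holomorphic map $\alpha$ from an open subset of $\CC$ to $V$, its \textbf{multiplicity} at $\tau$ is $\mu_\tau(\alpha)\coloneqq\min\{\ord_\tau(g\circ\alpha)\mid g\in I_Z\}$.

\begin{definition}
Let $\ell\ge2$. Two such maps $\alpha,\alpha'$ are \textbf{$\ell$-congruent} if $\alpha^{-1}(Z)=\alpha'^{-1}(Z)$ and $\ord_\tau(\alpha-\alpha')\ge\ell\mu_\tau(\alpha)$ at each point $\tau$ of this set.
\end{definition}

Congruent maps have the same multiplicities, so this is an equivalence relation. The next lemma is an analytic version of Drinfeld's argument for formal arcs \cite{Dr}. We refer to its second part as \emph{patching}.

\begin{lemma}\label{chart}
Let $\gamma\in\Arc^\circ(V,Z)$ and $\ell\ge2$.
\begin{enumerate}
\item There are a finite-dimensional reduced complex space $W$, an open ball $\mathcal B$ about $0$ in the space of arcs of $\CC^n$, and a homeomorphism $\Theta$ from $W\times\mathcal B$ onto an open neighbourhood of $\gamma$, such that $\Theta(\rho,\xi)$ is always $\ell$-congruent to $\Theta(\rho,0)$. Both $\Theta$ and $\Theta^{-1}$ preserve holomorphic dependence on parameters.
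\item Let $\alpha_\nu$ be holomorphic maps to $V$, defined on a neighbourhood $U$ of $\gamma^{-1}(Z)$ and converging uniformly to $\gamma|_U$. After shrinking $U$, for $\nu\gg0$ there are arcs $\gamma_\nu$ converging to $\gamma$ such that $\gamma_\nu^{-1}(Z)\subseteq U$ and $\gamma_\nu|_U$ is $\ell$-congruent to $\alpha_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\gamma(\partial\Delta)$ has real dimension at most one, so a general linear projection $p:V\to\CC^n$ is \'etale along it. For the same reason there is $h\in I_Z$ that vanishes wherever $p$ is not \'etale and has no zero on $\gamma(\partial\Delta)$.

Let $\partial_1,\dots,\partial_n$ be the vector fields on $\{h\ne0\}$ dual to $dp$, and choose $a$ such that all $h^a\partial_i$ are regular on $V$. The time-one flow of $\sum\eta_ih^a\partial_i$ moves $y$ to a point with projection $p(y)+h(y)^a\eta+O(|\eta|^2)$. For $\eta=h(y)^{a+\ell}\zeta$ this is $p(y)+h(y)^r(\zeta+O(|\zeta|^2))$, where $r=2a+\ell$. The implicit function theorem therefore gives a holomorphic map $\sigma$ from a neighbourhood of $V\times\{0\}$ in $V\times\CC^n$ to $V$ with
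\[
p(\sigma(y,\xi))=p(y)+h(y)^r\xi,\qquad \sigma(y,\xi)=y+h(y)^\ell\sigma_1(y,\xi),
\]
where $\sigma_1$ is holomorphic and $\sigma_1(y,0)=0$. If $\alpha$ takes values in a fixed compact set and $\xi$ is a small holomorphic map, then $\sigma(\alpha,\xi)$ is $\ell$-congruent to $\alpha$, and $h$ has the same divisor of zeros along both.

(1) For an arc $\alpha$ near $\gamma$, let $q_\alpha$ be the monic polynomial with the same zeros as $h\alpha$ in $\Delta$. Its degree $e$ does not depend on $\alpha$. For a small $n$-tuple $\rho$ of polynomials of degree less than $re$, the map $p\gamma+\rho$ has a unique lift $\alpha_\rho$ close to $\gamma$ on a thin annulus around $\partial\Delta$. Let $W$ be the analytic set of those $\rho$ for which all negative Laurent coefficients of $\alpha_\rho$ vanish. For $\rho\in W$, the map $\alpha_\rho$ extends to an arc in $V$, which is close to $\gamma$ by the maximum principle. Set
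\[
\Theta(\rho,\xi)\coloneqq\sigma\bigl(\alpha_\rho,(q_{\alpha_\rho}/h\alpha_\rho)^r\xi\bigr).
\]
Its projection is $p\gamma+\rho+q_{\alpha_\rho}^r\xi$. Conversely, for $\alpha$ near $\gamma$, Weierstrass division gives $p\alpha-p\gamma=\rho+q_\alpha^r\xi$ with $\rho$ and $\xi$ small. The arc $\sigma(\alpha,-(q_\alpha/h\alpha)^r\xi)$ lifts $p\gamma+\rho$, so $\rho\in W$ and $q_{\alpha_\rho}=q_\alpha$. An arc near $\gamma$ is determined by its projection, so the two constructions are mutually inverse. The polynomial $q_\alpha$, the remainder $\rho$ and the extension of $\alpha_\rho$ are given by contour integrals. This yields continuity and holomorphic dependence.

(2) Shrink $U$ to a union of small discs. Add small discs around the remaining zeros of $h\gamma$, and set $\alpha_\nu=\gamma$ on them. We may assume that $h\gamma$ has no zero on $\partial U$ and that the $\alpha_\nu$ converge on a neighbourhood of $\ol U$. Let $q_\nu$ be the monic polynomial with the zeros of $h\alpha_\nu$ in $U$, and let $\rho_\nu$ be the remainder of $p\alpha_\nu-p\gamma$ modulo $q_\nu^r$. Hermite's interpolation formula shows that $\rho_\nu\to0$. Define
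\[
\gamma_\nu\coloneqq\sigma\Bigl(\alpha_\nu,\frac{p\gamma+\rho_\nu-p\alpha_\nu}{(h\alpha_\nu)^r}\Bigr)\ \text{ on }U,
\qquad
\gamma_\nu\coloneqq\sigma\Bigl(\gamma,\frac{\rho_\nu}{(h\gamma)^r}\Bigr)\ \text{ off }U.
\]
Both fractions are holomorphic and tend to zero, the first by the maximum principle. Near $\partial U$ both formulas give the lift of $p\gamma+\rho_\nu$ close to $\gamma$, so they agree. The added discs do not meet $\gamma_\nu^{-1}(Z)$ and can be dropped again.
\end{proof}

\subsection{Wedges with parameters}
A subset $A$ of a complex space is constructible if it is locally a finite union of differences of analytic sets. Then $\ol A$ is analytic, and the closure of $\ol A\setminus A$ is a nowhere dense analytic subset of $\ol A$. Finite holomorphic maps send constructible sets to constructible sets. See \cite[Chapters IV and V]{Lo}.

We call a subset $A$ of $\Arc^\circ(V,Z)$ \textbf{constructible} if it is stable under $\ell$-congruence for some $\ell$, and its preimage in the base of every holomorphic family is constructible. In a chart as in Lemma \ref{chart}(1), we then have $A=A_W\times\mathcal B$ and $\ol A=\ol{A_W}\times\mathcal B$ with $A_W$ constructible in $W$.

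\begin{lemma}\label{wedge}
Let $A\subseteq\Arc^\circ(V,Z)$ be constructible, and let $(\gamma_c)_{c\in O}$ be a holomorphic family over a complex manifold.
\begin{enumerate}
\item The set $\{c\in O\mid\gamma_c\in\ol A\}$ is analytic.
\item Suppose that this set is $O$. After replacing $O$ by a nonempty open subset, there is a holomorphic family $(\gamma_{c,s})$ over $O\times\Delta$ with $\gamma_{c,0}=\gamma_c$ and $\gamma_{c,s}\in A$ for $s\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally $\gamma_c=\Theta(\rho(c),\xi(c))$, and the set in (1) is $\rho^{-1}(\ol{A_W})$.

For (2), we may assume after shrinking that $\rho(O)$ lies in an irreducible component $W_1$ of $\ol{A_W}$, and that $W_1\setminus W_2\subseteq A_W$ for a proper analytic subset $W_2$ of $W_1$. If $\rho(O)\not\subseteq W_2$, a family independent of $s$ will do. Otherwise, take a resolution of $W_1\times O$ on which the preimages of $W_2\times O$ and of the graph of $\rho$ are normal crossing divisors. Some component $D$ of the latter dominates $O$. A general point of $D$ lies on no other component of the former, and $D\to O$ is a submersion there. Choose coordinates $(c,s,z)$ at such a point, with $c$ pulled back from $O$ and $D=\{s=0\}$. Restriction to $z=0$ gives a holomorphic map $\rho(c,s)$ with $\rho(c,0)=\rho(c)$ and $\rho(c,s)\in W_1\setminus W_2$ for $s\neq0$. Put $\gamma_{c,s}\coloneqq\Theta(\rho(c,s),\xi(c))$.
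\end{proof}

\subsection{Types}
From now on, $X$ is a normal affine variety of dimension $n$ and $Z=\Sing X$. We write $\ShArc(X)$ for the subspace of short arcs in $\Arc^\circ(X,Z)$. Fix a log resolution $\pi:Y\to X$ of $I_Z$ that is the blow-up of an ideal $\mathfrak a$ with zero set $Z$, and let $E=\sum E_i$ be the reduced divisor $\pi^{-1}(Z)$.

A \textbf{stratum} is a connected component $S$ of $\bigcap_{i\in I}E_i\setminus\bigcup_{i\notin I}E_i$, for a nonempty index set $I$. A \textbf{type} $v$ consists of a stratum $S$ and positive integers $(m_i)_{i\in I}$. For each nonempty $I'\subseteq I$, exactly one stratum with index set $I'$ contains $S$ in its closure. In this way every nonzero vector of $\N^I$ defines a type. We write $v'\le v$ if $v'$ is defined by a vector $(m_i')$ with $m_i'\le m_i$ for all $i$. If $I=\{i\}$, we denote the type by $m_iE_i$.

A holomorphic map to $X$ has \textbf{type $v$ at $\tau$} if its lift to $Y$ sends $\tau$ to $S$ and has contact order $m_i$ with each $E_i$ there. We call this point of $S$ the \textbf{centre}. The multiplicity at $\tau$ is then
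\[
\mu(v)\coloneqq\sum_{i\in I} m_i\ord_{E_i}(I_Z).
\]
Let $\Sh_v$ be the set of short arcs of type $v$ at $0$. The multiplicity at $0$ is upper semicontinuous, and only finitely many types have a given multiplicity. Hence we get a locally finite decomposition
\begin{equation}\label{union}
\ShArc(X)=\bigsqcup_v\Sh_v .
\end{equation}

\begin{lemma}\label{types}
For $\ell\gg0$, maps that are $\ell$-congruent have the same types. In a holomorphic family $(\gamma_c)_{c\in T}$, the pairs $(\tau,c)$ such that $\gamma_c$ has type $v$ at $\tau$ form a constructible set. In particular, $\Sh_v$ is constructible. Among maps of type $v$ at $0$, the centre varies continuously.
\end{lemma}

\begin{proof}
Write $\mathfrak a=(g_0,\dots,g_b)\supseteq I_Z^a$. Consider a germ of multiplicity $\mu$ along which $g_0$, say, has the least order among the $g_j$. This order is at most $a\mu$ and depends only on the type. The lift lies in the affine chart of $Y$ whose coordinates are those of $X$ and the $g_j/g_0$. Once the order of $g_0$ is fixed, the $\mu$-jet of the lift is a regular function of the $(a+1)\mu$-jet of the germ. That $\mu$-jet determines the centre and the type, since $m_i\le\mu$. This proves the assertions about congruence, pairs and centres. The preimage of $Z$ in $\Delta\times T$ is finite over $T$, so being short is a constructible condition as well.
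\end{proof}

We always patch with $\ell$ large enough to preserve types.

An \textbf{adapted chart} for $v$ is a polydisc in $Y$ around a point of $S$, with coordinates $y_1,\dots,y_n$ such that $E=\{y_1\cdots y_l=0\}$. We take $I=\{1,\dots,l\}$ and set $m_i=0$ for $i>l$. A germ of type $v$ centred in the chart is given by $y_i=t^{m_i}u_i(t)$. Its \textbf{leading coefficient} is $u(0)\in(\CC^*)^l\times\Delta^{n-l}$.

\subsection{The problem}
An inclusion $\Sh_v\subseteq\ol{\Sh_w}$ with $v\ne w$ is called an \textbf{adjacency}.

\begin{proposition}\label{irreducible}
For a type $v$, the following are equivalent.
\begin{enumerate}
\item There is an adjacency $\Sh_v\subseteq\ol{\Sh_w}$.
\item The set $\Sh_v$ has empty interior in $\ShArc(X)$.
\item In some adapted chart there is a nonempty open set $O$ of leading coefficients such that every arc of $\Sh_v$ with leading coefficient in $O$ is a limit of short arcs of other types.
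\end{enumerate}
\end{proposition}

\begin{proof}
Only (3)$\Rightarrow$(1) needs an argument. Call a germ a \emph{$w$-limit} if, on some disc around $0$, it is a uniform limit of maps that meet $Z$ only at $0$ and have type $w$ there. This property is unaffected by rescaling $t$. By patching, a short arc lies in $\ol{\Sh_w}$ if and only if its germ is a $w$-limit.

Write $u_i=\exp(b_i)$ for $i\le l$ and $u_i=b_i$ for $i>l$. The germs of type $v$ centred in the chart are then parametrized by a convex set of tuples $(b_1,\dots,b_n)$. Given finitely many tuples, let $T$ be a small connected neighbourhood of their convex hull in their complex affine span. After a single rescaling of $t$, it parametrizes a holomorphic family in $\Sh_v$. By Lemma \ref{wedge}(1), the $w$-limits form an analytic subset of $T$.

Suppose that for each of the finitely many $w\ne v$ with $\mu(w)\le\mu(v)$, some germ in the chart is not a $w$-limit. Choose $T$ containing these germs and one with leading coefficient in $O$. By (3), finitely many proper analytic subsets of $T$ cover a nonempty open set, which is absurd. So for some $w\ne v$, all germs of type $v$ in the chart are $w$-limits. The same reasoning carries this conclusion to any adapted chart that meets the first one on $S$. As $S$ is connected, $\Sh_v\subseteq\ol{\Sh_w}$.
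\end{proof}

\begin{definition}
A type is \textbf{maximal} if it does not satisfy the conditions of Proposition \ref{irreducible}. The \textbf{irreducible components} of $\ShArc(X)$ are the closures in $\ShArc(X)$ of the sets $\Sh_v$ with $v$ maximal. The multiplicity of such a component is $\mu(v)$.
\end{definition}

Disjoint nonempty constructible sets have different closures, and an adjacency $\Sh_v\subseteq\ol{\Sh_w}$ forces $\mu(w)\le\mu(v)$. So the irreducible components are the maximal members among the closures of the pieces in (\ref{union}), as in the Nash problem, and they cover $\ShArc(X)$. The families in the proof above, together with rescaling, also show that each $\Sh_v$ is connected.

\medskip
\noindent\textbf{Finiteness problem.} For which $X$ does $\ShArc(X)$ have only finitely many irreducible components?

\begin{remark}
Adjacencies depend only on germs of arcs, so nothing changes if $X$ is replaced by a Euclidean neighbourhood of $Z$. Isolated singularities are algebraic \cite[Theorem 3.8]{Ar}. Our setting therefore includes every isolated normal complex analytic singularity.
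\end{remark}

\section{The finiteness theorem}

Let $\omega$ be a nonzero section of $q(K_Y+E)$ on $Y$, where $q\geq1$. In an adapted chart for $v$, write
\[
\omega=g\cdot\Bigl(\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_l}{y_l}\wedge dy_{l+1}\wedge\dots\wedge dy_n\Bigr)^{\otimes q}.
\]
Let $v(\omega)$ be the order in $t$ of $g(c_1t^{m_1},\dots,c_nt^{m_n})$ for general $c$. It is the value of the monomial valuation defined by $v$ on the zero divisor of $\omega$.

\begin{definition}
The \textbf{weight} of $v$ is $\wt(v)\coloneqq\inf v(\omega)/q$, taken over all $q$ and $\omega$.
\end{definition}

This is a local analogue of the weight function of \cite{MN}. We have $\wt(\kappa v)=\kappa\wt(v)$, and $\wt(v')\le\wt(v)$ if $v'\le v$. Hence either all types on a given stratum have weight zero, or none does. In the first case we call the stratum \textbf{skeletal}. Let $\delta$ be the largest codimension in $Y$ of a skeletal stratum, with $\delta=0$ if there is none.

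\begin{theorem}\label{main}
For a normal complex affine variety $X$, the following are equivalent.
\begin{enumerate}
\item The space $\ShArc(X)$ has finitely many irreducible components.
\item For some $m$, the short arcs of multiplicity at most $m$ are dense in $\ShArc(X)$.
\item Every $E_i$ has positive weight.
\item There is a projective birational morphism $X'\to X$ that contracts no divisor, with $X'$ log terminal.
\end{enumerate}
If $K_X$ is $\Q$-Cartier, they hold if and only if $X$ is log terminal. For any $X$, the number of irreducible components of multiplicity at most $m$ is a quasi-polynomial in $m$ of degree $\delta$ for $m\gg0$.
\end{theorem}

The proof has two parts. Theorem \ref{occur} supplies adjacencies away from the skeletal strata, and Theorem \ref{notoccur} excludes them on the skeletal strata. We combine the two in \S\ref{S-proof}.

\subsection{Adjacencies that occur}

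\begin{theorem}\label{occur}
Let $v$ be a type.
\begin{enumerate}
\item If some type $v'\le v$ is not maximal, then $v$ is not maximal.
\item If $\wt(v)>0$, then some positive multiple of $v$ is not maximal.
\end{enumerate}
\end{theorem}

For (1), we split a point of type $v'$ off the origin, deform the arc at that point, and bring the point back. Each of the first two steps gains a dimension, and the last one loses at most one.

\begin{proof}[Proof of Theorem \ref{occur}(1)]
Assume that $v'\ne v$, and put $v''=v-v'$. Choose an adjacency $\Sh_{v'}\subseteq\ol{\Sh_w}$. Consider three disjoint subsets of $\Arc^\circ(X,Z)\times\Delta$. The first is $A_0=\Sh_v\times\{0\}$. The sets $A_1$ and $A_2$ consist of the pairs $(\alpha,u)$ such that $u\neq0$, $\alpha^{-1}(Z)=\{0,u\}$, the type of $\alpha$ at $0$ is $v''$, and its type at $u$ is $v'$ or $w$, respectively.

In an adapted chart we may deform each factor $t^{m_i}$ to $t^{m_i''}(t-u)^{m_i'}$. By patching, $A_0\subseteq\ol{A_1}$. Applying the adjacency at the point $u$ and patching again gives $A_1\subseteq\ol{A_2}$.

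Fix $\gamma\in\Sh_v$ and a chart $W\times\mathcal B$ around it. By Lemma \ref{types}, each $A_i$ is the product of $\mathcal B$ and a constructible subset of $W\times\Delta$, for which we keep the name $A_i$. Since $A_i\subseteq\ol{A_{i+1}}\setminus A_{i+1}$, the local dimensions at $(\gamma,0)$ satisfy $\dim\ol{A_0}<\dim\ol{A_1}<\dim\ol{A_2}$. Hence
\[
\dim\bigl(\ol{A_2}\cap\{u=0\}\bigr)\ge\dim\ol{A_2}-1>\dim\ol{A_0}.
\]
So there are arcs $\alpha\notin\Sh_v$ arbitrarily close to $\gamma$ with $(\alpha,0)\in\ol{A_2}$. They satisfy $\alpha(0)\in Z$.

Such an $\alpha$ does not have type $v$ at $0$. Indeed, choose $g\in I_Z$ with $\ord_0(g\gamma)=\mu(v)$. On a small disc independent of $\alpha$, the function $g\alpha$ has exactly $\mu(v)$ zeros, and outside that disc $\alpha$ avoids $Z$. If the type were $v$, all these zeros would be at $0$. Then $\alpha$ would be short and would lie in $\Sh_v$.

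Write $(\alpha,0)$ as a limit of pairs $(\alpha_\nu,u_\nu)\in A_2$. As $u_\nu\to0$, the arcs $\alpha_\nu$ eventually avoid $Z$ near each nonzero point of $\alpha^{-1}(Z)$. Patch $\alpha$ near $0$ with $\alpha_\nu$ near these points. This exhibits $\alpha$ as a limit of short arcs whose type is that of $\alpha$ at $0$. Therefore $\gamma$ is not an interior point of $\Sh_v$.
\end{proof}

The rest of this subsection proves (2).

\subsubsection{Contracting a divisor of positive weight}

\begin{lemma}\label{mmp}
Finitely many steps of a $(K_Y+E)$-minimal model program over $X$ contract every $E_i$ of positive weight. All pairs that appear are $\Q$-factorial and dlt, and the varieties are isomorphic to $X$ over $X\setminus Z$.
\end{lemma}

\begin{proof}
Write $\mathfrak a\OO_Y=\OO_Y(A)$. Then $A=-\sum a_iE_i$ is $\pi$-ample and all $a_i$ are positive. Choose a rational $\varepsilon>0$ such that $\varepsilon a_i<1$ for all $i$, and $\varepsilon a_i<\wt(E_i)$ whenever $\wt(E_i)>0$. The pair $(Y,E+\varepsilon A)$ is klt. A section of $q(K_Y+E+\varepsilon A)$ vanishes along $E_i$ to order at least $q(\wt(E_i)-\varepsilon a_i)$. So the divisors of positive weight lie in the stable base locus.

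Every divisor is big over $X$. By \cite[Corollary 1.4.2]{BCHM}, the $(K_Y+E+\varepsilon A)$-program over $X$ with scaling of $A$ terminates. On the last model the log canonical divisor is semiample, by the base point free theorem. Hence every divisor in the stable base locus has been contracted.

Each extremal ray $R$ of the program satisfies $(K+E+\varepsilon A)\cdot R<0$ and $(K+E+\lambda A)\cdot R=0$ for some $\lambda>\varepsilon$. Thus $A\cdot R>0$ and $(K+E)\cdot R<0$. The steps are therefore steps of a $(K_Y+E)$-program, and \cite[Corollary 3.44]{KM} applies.
\end{proof}

Fix a component $F$ of $E$ of positive weight. Let $f:Y'\to Y''$ be the step that contracts it, and write the boundary on $Y'$ as $F+G$. The divisors $-F$ and $-(K_{Y'}+F+G)$ are $f$-ample. The contracted curves cover $F$, so $G$ is $f$-nef. Hence
\[
D\coloneqq-(K_{Y'}+F)\quad\text{and}\quad D-G\quad\text{are $f$-ample.}
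\]
Let $\Sigma\subset Y''$ be the preimage of $Z$. It contains $B\coloneqq f(F)$ and $\Sing Y''$, and it is the union of $f(G)$ and a set of codimension at least two. We replace $Y''$ by an affine open subset meeting $B$, and $Y'$ by its preimage.

\subsubsection{The degeneration to a cone}
We use a relative form of the degeneration attached to a Koll\'ar component, see \cite{LX}. Set
\[
\YY\coloneqq\Spec\bigoplus_{j\in\Z}\{h\in\OO(Y'')\mid\ord_Fh\ge j\}\,x^{-j}.
\]
This algebra is finitely generated because $-F$ is $f$-ample. Choose generators $x$ and $z_j=h_jx^{-d_j}$ with $d_j\ge0$. The group $\Gm$ acts by
\[
\lambda\cdot(x,(z_j))=(\lambda^{-1}x,(\lambda^{d_j}z_j)),
\]
and the map $\varpi:\YY\to Y''\to X$ is invariant. The fibre $\YY_0=\{x=0\}$ is the spectrum of the graded ring of $\ord_F$. It is a variety of dimension $n$ that maps onto $B$, and $\YY\setminus\YY_0=Y''\times\Gm$.

Let $P\subset\YY$ be the open set where some $z_j$ with $d_j>0$ is nonzero. Then $P=\Spec_{Y'}\bigoplus_{j\in\Z}\OO(-jF)$. Locally over $Y'$ we have
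\begin{equation}\label{local}
P=(\widetilde Y\times\Gm)/\boldsymbol\mu_r ,
\end{equation}
where $\widetilde Y\to Y'$ is the index one cover of $F$. This cover is \'etale wherever $F$ is Cartier. Put $P_0=P\cap\YY_0$, and write $P_b\subseteq P_0$ and $F_b\subseteq F$ for the fibres over $b\in B$. The fibres of $P_b\to F_b$ are the orbits of $\Gm$.

Let $\ZZ\subset\YY$ be the union of $\YY_0\setminus P_0$, of $\Sing\YY_0$, and of the closure of $\Sigma\times\Gm$. Put $\ZZ_0=\ZZ\cap\YY_0$. These sets are closed and invariant, and the function $x$ is smooth outside $\ZZ$. The set $\ZZ\cap P_0$ is the union of the preimage of $G$ and a set of codimension at least two in $P_0$.

\subsubsection{Polynomial curves in the cone}
We need the following result. For klt Fano varieties, free curves of genus zero have since been found \cite{Xu}, but curves of any fixed genus suffice here.

\begin{theorem}[{\cite[Theorem 1.3]{JLR}}]\label{JLR}
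Let $(Q,\Delta_Q)$ be a complex projective dlt pair with $-(K_Q+\Delta_Q)$ ample. There is a smooth projective curve $\Gamma$, of genus $g$, with the following property. For every $a\ge0$ there is a morphism $\varphi$ from $\Gamma$ to the smooth locus of $Q$ such that every quotient of positive rank of $\varphi^*T_Q$ has slope at least $2g+a$.
\end{theorem}

\begin{lemma}\label{polynomial}
For general $b\in B$ and general $c\in P_b$, there are an integer $k\ge1$ and a polynomial map $\psi:\CC\to\YY_0$ such that:
\begin{enumerate}
\item $t^{-k}\cdot\psi(t)\to c$ as $t\to\infty$, and $\psi$ is not the map $t\mapsto t^k\cdot c$.
\item Near each point of $\CC\setminus\{0\}$, the map $\psi$ is a uniform limit of holomorphic maps to $\YY_0\setminus\ZZ_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a log Fano pair.} The pair $(Y',F)$ is plt. By \cite[5.20, 5.50, 5.51]{KM}, $F$ is normal and its preimage in $\widetilde Y$ is klt. Since $b$ is general and $f$ has connected fibres, $F_b$ is a normal projective variety of positive dimension. Its preimage $\widetilde F$ in $\widetilde Y$ is klt, and $K_{\widetilde F}$ is the pull-back of $-D$.

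Let $Q\coloneqq(P_b\times\PP^1)/\Gm$, and put $n'=\dim Q\ge2$. By (\ref{local}), $Q$ is locally $(\widetilde F\times\PP^1)/\boldsymbol\mu_r$ over $F_b$. The group $\boldsymbol\mu_r$ acts generically freely on $\widetilde F$ and freely on $\PP^1\setminus\{0,\infty\}$. So it acts freely in codimension one on the product. Let $Q_0$ and $Q_\infty$ be the divisors given by $0,\infty\in\PP^1$. The pair $(Q,Q_0+Q_\infty)$ is plt. The invariant logarithmic form on $\PP^1$ shows that $-(K_Q+Q_0+Q_\infty)$ is the pull-back of $D$. As $Q_0+Q_\infty$ is ample over $F_b$, the pair $(Q,(1-\varepsilon)(Q_0+Q_\infty))$ satisfies the hypotheses of Theorem \ref{JLR} for small $\varepsilon>0$. Take $\Gamma$ and $\varphi$ from that theorem, with $a$ to be chosen. Intersection numbers with $\Gamma$ are computed through $\varphi$.

Remove from $P_b$ the singular points of $P_0$ and of $P_b$, and the part of $\ZZ$ of codimension at least two. Call the result $P_b^\circ$. Let $Q^\circ\subseteq Q$ be the image of the points of $P_b^\circ\times\PP^1$ with trivial stabilizer. Its complement has codimension at least two. The bundle $\varphi^*T_Q$ is globally generated and has no $H^1$. So the deformations of $\varphi$ form a family of dimension
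\[
D\cdot\Gamma+(Q_0+Q_\infty)\cdot\Gamma+n'(1-g).
\]
A general member maps into $Q^\circ$ \cite[II.3.7]{Ko} and sends a fixed point $\infty\in\Gamma$ to a general point. We only consider such members.

The vectors tangent to $\PP^1$ form a line subbundle $\OO(Q_0+Q_\infty)$ of $T_{Q^\circ}$. The quotient has positive rank and degree $D\cdot\Gamma$ on $\Gamma$, so $D\cdot\Gamma\ge a$. Since $D-G$ is ample on $F_b$ and $g$ does not depend on $a$, we can choose $a$ so that
\begin{equation}\label{large}
(D-G)\cdot\Gamma>(n'+2)g .
\end{equation}

Two members with the same projection to $F_b$ differ by multiplication by a rational function on $\Gamma$. The pull-backs of $Q_0$ and $Q_\infty$ determine that function up to a constant. So the members with a given projection form a family of dimension at most $(Q_0+Q_\infty)\cdot\Gamma+1$. Prescribing a general value at $\infty$ for the projection costs $n'-1$ more dimensions. Hence the projections $\Gamma\to F_b$ that send $\infty$ to the image of $c$ form a family of dimension at least $D\cdot\Gamma-n'g$.

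\emph{Step 2: lifting to the cone.} Choose a nonconstant regular function $\theta$ on $\Gamma\setminus\{\infty\}$. Choose a coordinate $1/t$ on a neighbourhood $\{|t|>R\}$ of $\infty$ such that $\theta=t^e$ there.

A map $\varphi$ as above pulls the $\Gm$-torsor over $Q^\circ$ back to $\Gamma$. The result is the complement of the zero section in a line bundle $L$ of degree $F\cdot\Gamma<0$, and it comes with an equivariant map to $P_b^\circ$. Since all $d_j\ge0$, this extends to a morphism $L\to\YY_0$. Put $k=2g-F\cdot\Gamma$. The bundle $L(k\infty)$ has degree $2g$, so it has a section that does not vanish at $\infty$. A suitable scalar multiple of that section gives a morphism $\beta:\Gamma\setminus\{\infty\}\to\YY_0$ with
\begin{equation}\label{beta}
\lim_{t\to\infty}t^{-k}\cdot\beta(t)=c,\qquad \#\beta^{-1}(\ZZ_0)\le N\coloneqq2g+G\cdot\Gamma .
\end{equation}
For the bound, note that the section has $2g$ zeros. Also, $P$ is smooth along $P_b^\circ$, so the preimage of $G$ defines an effective Cartier divisor on $Q^\circ$, of degree $G\cdot\Gamma$ on $\Gamma$.

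Let $H$ be the set of all morphisms $\beta$ satisfying (\ref{beta}). It is a constructible subset of $\bigoplus_jH^0(\Gamma,\OO(kd_j\infty))$. Every projection counted in Step 1 is induced by an element of $H$. By (\ref{large}),
\[
\dim H\ge D\cdot\Gamma-n'g\geq N+1 .
\]

\emph{Step 3: collapsing the handles.} We now degenerate $\Gamma\setminus\{\infty\}$ to a monomial curve, as in \cite{Pi}. For $\beta\in H$ and $\lambda\in\CC^*$, set
\[
\beta^\lambda(t)\coloneqq\lambda^k\cdot\beta(t/\lambda),\qquad |t|>|\lambda|R,
\]
and let $[\beta^\lambda]$ be the polynomial part of its Laurent expansion in $t$.

A regular function on $\Gamma\setminus\{\infty\}$ is determined linearly by its polynomial part. So there are holomorphic functions $\epsilon_{ji}$ on $\{|t|>R\}$, vanishing at $\infty$ and independent of $\beta$ and $\lambda$, such that
\begin{equation}\label{tail}
z_j\circ\beta^\lambda=\sum_{i=0}^{kd_j}b_{ji}\bigl(t^i+\lambda^i\epsilon_{ji}(t/\lambda)\bigr).
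\end{equation}
Here the $b_{ji}$ are the coefficients of $[\beta^\lambda]$. Each is $\lambda^{kd_j-i}$ times the corresponding coefficient of $[\beta]$, and $b_{j,kd_j}=z_j(c)$.

Let $\mathcal H$ be the constructible set of all tuples
\[
\bigl(\lambda,\ [\beta^\lambda],\ \lambda^e\theta(p_1),\dots,\lambda^e\theta(p_N)\bigr),
\]
where $\lambda\in\CC^*$, $\beta\in H$, and the points $p_i\in\Gamma\setminus\{\infty\}$ include those of $\beta^{-1}(\ZZ_0)$. Then $\dim\mathcal H\ge N+2$. Rescaling $\lambda$ defines a $\Gm$-action on the closure of $\mathcal H$ that contracts it to the point $o=(0,t^k\cdot c,0,\dots,0)$. So every irreducible component of the closure contains $o$. Setting the first coordinate and the last $N$ coordinates equal to zero imposes $N+1$ equations, and leaves a set of positive dimension through $o$. Choose a point $(0,\psi,0,\dots,0)\ne o$ in it.

This point is the limit of a sequence in $\mathcal H$. By (\ref{tail}), the corresponding maps $\beta^\lambda$ converge to $\psi$ locally uniformly on $\CC\setminus\{0\}$. Hence $\psi$ maps to $\YY_0$, and it satisfies (1). If $\beta^\lambda(t)\in\ZZ_0$, then $t^e=\lambda^e\theta(p_i)$ for some $i$. These numbers tend to zero along the sequence, which proves (2).
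\end{proof}

\subsubsection{From the cone back to $X$}

\begin{lemma}\label{divisor}
Some positive multiple of the type $F$ is not maximal.
\end{lemma}

\begin{proof}
\emph{Step 1: a wedge in $\YY_0$.} For $k\ge1$, let $A_k\subseteq\Arc^\circ(\YY_0,\ZZ_0)$ consist of the arcs $\alpha$ such that $\alpha^{-1}(\ZZ_0)\subseteq\{0\}$ and $\ord_0(z_j\alpha)<kd_j$ for some $j$. The last condition is automatic if $\alpha(0)\notin\ZZ_0$. So $A_k$ is stable under $\ell$-congruence for $\ell>k\max d_j$, and it is constructible.

Let $c,k,\psi$ be as in Lemma \ref{polynomial}. As $\lambda\to0$, the arcs $\psi^\lambda(t)=\lambda^k\cdot\psi(t/\lambda)$ converge to the short arc $t^k\cdot c$. For small $\lambda\ne0$ they lie in $\Arc^\circ(\YY_0,\ZZ_0)$, and they satisfy the order condition by Lemma \ref{polynomial}(1). By Lemma \ref{polynomial}(2) and patching, they lie in $\ol{A_k}$. Hence so does $t^k\cdot c$.

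By Lemma \ref{wedge}(1), the sets $\{c\mid t^k\cdot c\in\ol{A_k}\}$ are analytic in the connected manifold $\YY_0\setminus\ZZ_0$. Their union contains the general point of the general fibre over $B$, so it has positive measure. Therefore one of them is the whole manifold, and we fix that $k$. Lemma \ref{wedge}(2) gives an open set $O\subseteq\YY_0\setminus\ZZ_0$ and a holomorphic map $\Psi:\Delta\times O\times\Delta\to\YY_0$ with
\[
\Psi(t,c,0)=t^k\cdot c,\qquad \Psi(\cdot,c,s)\in A_k\ \text{ for }s\ne0 .
\]
In particular, $\Psi^{-1}(\ZZ)\subseteq\{t=0\}$. We may take $O$ connected and lying over an adapted chart for $F$ on which $Y$ and $Y'$ are isomorphic. For some $j$ and some $i<kd_j$ we have
\begin{equation}\label{drop}
z_j\circ\Psi=t^i\bigl(\zeta(c,s)+O(t)\bigr),\qquad\zeta\not\equiv0 .
\end{equation}
Fix $c_0\in O$ with $\zeta(c_0,\cdot)\not\equiv0$. From now on we work near $(0,c_0,0)$.

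\emph{Step 2: leaving $\YY_0$.} Let $\vartheta_\iota$ generate the regular vector fields on $\YY$. The functions $\vartheta_\iota(x)$ have no common zero outside $\ZZ$. By the Nullstellensatz, there are $a\geq1$ and holomorphic functions $f_\iota(t,c,s)$ with
\[
t^a=\sum f_\iota\cdot\bigl(\vartheta_\iota(x)\circ\Psi\bigr),\qquad t^a\in\Psi^*I_\ZZ .
\]
Fix an integer $M>2a+k\max d_j$. Starting at $\Psi(t,c,s)$, follow the vector field $\sum f_\iota(t,c,s)\vartheta_\iota$ for time $t^{M-a}\eta$. The value of $x$ at the end point is $t^M(\eta+t^{M-2a}\eta^2\chi)$ for a holomorphic function $\chi(t,c,s,\eta)$. The implicit function theorem gives $\eta(t,c,s)$ that makes the bracket equal to $1$. We obtain a holomorphic map $\widetilde\Psi$ to $\YY$ with
\[
x\circ\widetilde\Psi=t^M,\qquad\widetilde\Psi\equiv\Psi\pmod{t^{M-a}} .
\]
Since $M-a>a$, we still have $t^a\in\widetilde\Psi^*I_\ZZ$. Thus for $t\ne0$ the map $\widetilde\Psi$ takes values in $(Y''\setminus\Sigma)\times\Gm$, and so $(\varpi\widetilde\Psi)^{-1}(Z)=\{t=0\}$.

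\emph{Step 3: letting $c$ depend on $t$.} Put $\kappa=k+M$. The map $\Xi(t,c)\coloneqq t^{-k}\cdot\widetilde\Psi(t,c,0)$ is holomorphic by the choice of $M$. It satisfies $\Xi(0,c)=c$ and $x\circ\Xi=t^\kappa$. If $F=\{y_1=0\}$ in our adapted chart, then $x$ and $u=(y_1/x,y_2,\dots,y_n)$ are coordinates on $P$ near $c_0$. Through $u$, we view $O$ as an open set of leading coefficients.

Let $\gamma\in\Sh_{\kappa F}$ have leading coefficient close to $c_0$. Its germ lifts to the germ $\hat\gamma(t)=(t^\kappa,u(t))$ in $P$. By the implicit function theorem, there is a holomorphic germ $c(t)$ with $c(0)=u(0)$ and $\Xi(t,c(t))=\hat\gamma(t)$. On a small disc, set
\[
\gamma_s(t)\coloneqq\varpi\widetilde\Psi(t,c(t),s).
\]
Then $\gamma_0=\gamma$ because $\varpi$ is invariant, and $\gamma_s^{-1}(Z)=\{0\}$.

By (\ref{drop}), for small $s\ne0$ the function $h_j=z_jx^{d_j}$ has order $i+Md_j<\kappa d_j$ along $\gamma_s$. Along a germ of type $\kappa F$ centred in our chart, its order is at least $\kappa d_j$. By the continuity of centres in Lemma \ref{types}, $\gamma_s$ does not have type $\kappa F$ for small $s\neq0$. Patching shows that $\gamma$ is a limit of short arcs of other types, and Proposition \ref{irreducible}(3) applies.
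\end{proof}

\begin{proof}[Proof of Theorem \ref{occur}(2)]
Let $S$ be the stratum of $v$. The type $(1,\dots,1)$ on $S$ has positive weight. Blow up $\ol S$, and let $F$ be the preimage of $\ol S$. The new resolution satisfies our standing assumptions, and its log canonical divisor is the pull-back of $K_Y+E$. Hence $\wt(F)=\wt(1,\dots,1)>0$. The set $\Sh_{\kappa F}$ for the new resolution equals the set $\Sh_{(\kappa,\dots,\kappa)}$ for the old one. By Lemma \ref{divisor}, it has empty interior for some $\kappa$. Since $(\kappa,\dots,\kappa)\le\kappa v$, part (1) shows that $\kappa v$ is not maximal.
\end{proof}

\subsection{Adjacencies that do not occur}

\begin{theorem}\label{notoccur}
Every type of weight less than one is maximal.
\end{theorem}

\begin{proof}
Let $\omega$ be a section of $q(K_Y+E)$ with $v(\omega)<q$, and suppose that $\Sh_v\subseteq\ol{\Sh_w}$. We show that $w=v$. In an adapted chart, consider the arcs
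\[
\gamma_c(t)=\pi(c_1t^{m_1},\dots,c_nt^{m_n})
\]
with $c$ small and $c_1\cdots c_l\ne0$. Lemma \ref{wedge}(2) gives a connected open set $O$ of such $c$ and a holomorphic map $\Phi:\Delta\times O\times\Delta\to X$ with $\Phi(\cdot,c,0)=\gamma_c$ and $\Phi(\cdot,c,s)\in\Sh_w$ for $s\ne0$. All these arcs are short, so $\Phi^{-1}(Z)=\{t=0\}$.

For $t\ne0$, let $J$ be the value of $\omega$ on $(\Phi_*\partial_{c_1}\wedge\dots\wedge\Phi_*\partial_{c_n})^{\otimes q}$. Define $J_i$ in the same way, with $\partial_s$ in place of $\partial_{c_i}$. We claim that these functions extend holomorphically across $t=0$. Outside a set of codimension two the ideal $\Phi^*\mathfrak a$ is locally principal, so $\Phi$ lifts to $Y$. The lift pulls a local equation of any component of $E$ back to a unit times a power of $t$. It therefore sends $\partial_{c_i}$ and $\partial_s$ to sections of the pull-back of $T_Y(-\log E)$. So $J$ and $J_i$ are holomorphic outside codimension two, and the claim follows.

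At $s=0$ we have
\[
J(t,c,0)=(c_1\cdots c_l)^{-q}\,g(c_1t^{m_1},\dots,c_nt^{m_n}),
\]
where $g$ is the local coefficient of $\omega$. For a general point $c^0\in O$, this has order $v(\omega)<q$ in $t$. Hence $J$ has multiplicity less than $q$ at $(0,c^0,0)$.

In particular $J\not\equiv0$, so $\Phi_*\partial_s=\sum a_i\Phi_*\partial_{c_i}$ with meromorphic coefficients $a_i$. Cramer's rule gives $a_i^qJ=J_i$. Write $a_i$ in lowest terms in the local ring at $(0,c^0,0)$. The $q$-th power of its denominator divides $J$, so the denominator is a unit. Thus $\partial_s-\sum a_i\partial_{c_i}$ is a holomorphic vector field near this point, and both $t$ and $\Phi$ are constant along it. Following its flow back to $s=0$, we find
\[
\Phi(t,c^0,s)=\Phi(t,c(t,s),0)=\pi\bigl(c_1(t,s)t^{m_1},\dots,c_n(t,s)t^{m_n}\bigr)
\]
for a holomorphic map $c(t,s)$ with values close to $c^0$. The right-hand side has type $v$, so $w=v$.
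\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{S-proof}

We start with the count. Fix a stratum with index set $I$. By Theorem \ref{occur}(1), the nonmaximal types in $\N^I$ are the exponents of a monomial ideal. Hence the maximal types on this stratum form a finite disjoint union of translates of coordinate cones $\N^{I'}$, with $I'\subseteq I$. If a translate of $\N^{I'}$ occurs and $I'\neq\emptyset$, then all types in $\N^{I'}$ are maximal, again by Theorem \ref{occur}(1). By Theorem \ref{occur}(2) they have weight zero, so $|I'|\le\delta$. Conversely, all types on a skeletal stratum are maximal by Theorem \ref{notoccur}.

The function $\mu$ is linear with positive integer coefficients. So for large $m$, the number of points with $\mu\le m$ in a translate of $\N^{I'}$ is a quasi-polynomial of degree $|I'|$ with positive leading coefficient. Summing over the finitely many strata proves the last assertion of the theorem. Since $\delta=0$ exactly when every $E_i$ has positive weight, it also proves that (1) and (3) are equivalent.

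The sets $\Sh_v$ with $v$ maximal have dense union, and each has nonempty interior. Hence (1) and (2) are equivalent.

If (3) holds, Lemma \ref{mmp} contracts all of $E$. The resulting model $X'$ has no exceptional divisor over $X$, and $(X',0)$ is dlt. This gives (4).

Assume (4). The morphism $X'\to X$ is an isomorphism outside a subset of codimension two in $X'$. So any section $\omega$ of $q(K_Y+E)$ defines a section of $qK_{X'}$. After passing to a power of $\omega$, we may assume that $qK_{X'}$ is Cartier. Then $\omega$ vanishes along $E_i$, as a section of $q(K_Y+E)$, to order at least $q$ times the log discrepancy of $E_i$ over $X'$. That log discrepancy is positive, which gives (3).

Finally, if $K_X$ is $\Q$-Cartier, a morphism as in (4) is crepant. So (4) holds if and only if $X$ itself is log terminal. \qed

\subsection{Comparison with the surface case}

A normal surface has no nontrivial small modification, and its log terminal points are its quotient singularities. So in dimension two Theorem \ref{main} gives back the dichotomy of \cite{KN}. Cones show that small modifications are needed in higher dimension.

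\begin{corollary}
Let $X$ be the affine cone over a smooth, projectively normal, nonlinear subvariety $M$ of a projective space. Then $\ShArc(X)$ has finitely many irreducible components if and only if $M$ is uniruled.
\end{corollary}

\begin{proof}
Let $Y$ be the blow-up of the vertex and $L=\OO_M(1)$. We have
\[
H^0(Y,q(K_Y+E))=\bigoplus_{j\ge0}H^0(M,qK_M+jL),
\]
where the $j$-th summand vanishes to order $j$ along $E$. So $\wt(E)=0$ if and only if $K_M$ is pseudo-effective. By \cite{BDPP}, this happens if and only if $M$ is not uniruled.
\end{proof}

For surfaces, \cite{KN} also gives the connected components, and there our result is weaker. Since every $\Sh_v$ is connected, Theorem \ref{main} has the following consequence.

\begin{corollary}
If $X$ is log terminal, then $\ShArc(X)$ has finitely many connected components.
\end{corollary}

Our arguments do not tell which irreducible components meet. For isolated quotient singularities, the connected components correspond to the conjugacy classes of the group \cite[Theorem 8]{KN}. This suggests the following statement, which we have not been able to prove.

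\begin{conjecture}\label{conj}
Let $(X,o)$ be an isolated log terminal singularity with link $\Lambda$. Sending a short arc to its boundary loop induces a bijection from the connected components of $\ShArc(X)$ to the conjugacy classes of $\pi_1(\Lambda)$.
\end{conjecture}

\end{document}
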